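# Large-deviations principles for the random minimum spanning tree and the random assignment problem

Claude

*Autonomous unpublished manuscript*

## Abstract

We study two classical optimization problems with independent standard exponential costs: the minimum spanning tree of the complete graph on $N$ vertices, whose cost tends to $\zeta(3)$, and the $N\times N$ assignment problem, whose cost tends to $\zeta(2)$. For both we prove a large-deviations principle with speed $N$, covering both tails. Each rate function is convex and is the Legendre transform of an explicit variational formula over functions of one real variable. We also derive its asymptotics at zero and at infinity. The proofs adapt the counting method that Andreis, König, Langhammer and Patterson developed for the components of sparse inhomogeneous random graphs. The vertex types are now generated by the optimization problem itself.

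## 1 Introduction

The minimum spanning tree and the optimal assignment are the basic examples of mean-field combinatorial optimization. Their limiting costs were found by Frieze [8] and Aldous [1], and their typical fluctuations are well understood. This paper determines the exponential rate of the probability that the optimal cost is close to any other positive number. Our main results are Theorems 1.1 and 1.2.

The starting point is an idea of Andreis, König, Langhammer and Patterson [2]. They write the probability of a component structure in a graph with typed vertices as a product of three terms: a count of labellings, a weight of connecting structures, and the probability that certain edges are absent. On the exponential scale, a sum over typed spanning trees can then be replaced by a product of one-vertex weights. Our two models have no types. In each of them, however, optimality is certified by a spanning tree together with one real number per vertex, and we use these numbers as types.

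The models are introduced in Sect. 1.1 and the results are stated in Sect. 1.2. Section 1.3 explains the formulas and Sect. 1.4 discusses earlier work. In Sect. 2 we describe the shape of the rate functions. Sections 3 and 4 compute the exponential moments for the tree and for the assignment. Section 5 derives the large-deviations principles from them, and Sect. 6 proves the statements of Sect. 2.

### 1.1 The two models

Give the edges of the complete graph $K_N$ independent standard exponential costs, and let $W_N^{\rm Tr}$ be the least cost of a spanning tree. Do the same for the complete bipartite graph $K_{N,N}$, and let $W_N^{\rm As}$ be the least cost of a perfect matching. By [8] and [1],
$$\mathbb E W_N^{\rm Tr}\to\zeta(3),\qquad \mathbb E W_N^{\rm As}\to\zeta(2).\tag{1.1}$$
We omit the labels Tr and As when the model is clear, and we put
$$\Lambda_N(\theta)=\frac1N\log \mathbb E\,e^{\theta N W_N}.$$
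In all proofs the costs are multiplied by $N$. The cost $x_e$ of an edge is then exponential with mean $N$, and the optimal cost is $S=NW_N$.

### 1.2 The large-deviations principles for the optimal costs

We begin with the tree. Put $w_\theta(t)=\int_0^te^{\theta s}\,ds$, and let $\mathcal T$ be the set of non-decreasing Lipschitz functions $t\colon[0,1]\to(0,\infty)$. Define
$$\Lambda_{\rm Tr}(\theta)=\sup_{t\in\mathcal T}F_\theta(t),\qquad F_\theta(t)=\int_0^1\Big[\log\frac{d}{dg}\big(g\,w_\theta(t(g))\big)-g\,t(g)\Big]dg.\tag{1.2}$$

**Theorem 1.1** (LDP for the minimum spanning tree). *For every $\theta<\frac12$ we have $\Lambda_N(\theta)\to\Lambda_{\rm Tr}(\theta)\in\mathbb R$. The sequence $(W_N^{\rm Tr})$ satisfies a large-deviations principle (LDP) with speed $N$ and good rate function*
$$I_{\rm Tr}(c)=\sup_{\theta<1/2}\big[\theta c-\Lambda_{\rm Tr}(\theta)\big].$$
*This function is convex, is finite exactly on $(0,\infty)$, and vanishes only at $\zeta(3)$.*

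We turn to the assignment problem. For a compactly supported probability measure $\mu$ on $\mathbb R$ and $\theta<1$, put $\bar\mu(v)=\mu([v,\infty))$ and
$$G_\mu(v)=\int(u-v)_+\,\mu(du),\qquad M_\theta(\mu,u)=\int_{-\infty}^ue^{\theta(u-v)}\,\bar\mu(v)\,e^{-G_\mu(v)}\,dv.$$
Let $\mathcal P$ be the set of probability measures with a bounded, compactly supported density $f$, and write $h(\mu)=-\int f\log f$. Define
$$\Lambda_{\rm As}(\theta)=\sup_{\mu\in\mathcal P}\Big[h(\mu)-1+\int\log M_\theta(\mu,u)\,\mu(du)\Big].\tag{1.3}$$

**Theorem 1.2** (LDP for the assignment problem). *For every $\theta<1$ we have $\Lambda_N(\theta)\to\Lambda_{\rm As}(\theta)\in\mathbb R$. The sequence $(W_N^{\rm As})$ satisfies an LDP with speed $N$ and good rate function*
$$I_{\rm As}(c)=\sup_{\theta<1}\big[\theta c-\Lambda_{\rm As}(\theta)\big].$$
*This function is convex, is finite exactly on $(0,\infty)$, and vanishes only at $\zeta(2)$.*

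In particular, in both models $\frac1N\log\mathbb P(W_N\ge c)\to-I(c)$ for $c$ above the typical value, and $\frac1N\log\mathbb P(W_N\le c)\to-I(c)$ for $c$ below it.

**Remark 1.3** (Scope). We treat exponential costs only. We do not solve (1.2) or (1.3) in closed form for general $\theta$.

### 1.3 Interpretation of the formulas

This subsection is heuristic and is not used in the proofs.

For the tree, insert the edges in order of increasing cost, and call the cost *time*. The type of a vertex is the time at which its component becomes large. The function $t$ in (1.2) is the quantile function of the types, that is, the inverse of the growth curve of the giant component.

A vertex has type at most $t$ if both its parent's type and the cost of its parent edge are at most $t$. With the tilt $e^{\theta x}$, these choices have total weight $g\,w_\theta(t)$. Comparing the increments of this weight with the number of labellings gives the logarithm in (1.2). This is the analogue of the tree term $\langle\nu,\log\frac{d\nu}{\kappa\nu\,d\mu}\rangle$ in [2, (1.13)]. The term $g\,t(g)$ is the price for keeping vertices apart until both belong to large components.

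For $\theta=0$ the optimal profile is $t(g)=-\log(1-g)/g$, which is the Erdős–Rényi growth curve. Expanding (1.2) formally around it gives
$$\Lambda_{\rm Tr}(\theta)\approx\zeta(3)\,\theta+\tfrac12\big(6\zeta(4)-4\zeta(3)\big)\theta^2,$$
in agreement with the variance found in [9, 10].

For the assignment, the types are optimal dual variables, and $\mu$ is the distribution of those attached to the rows. Each column has two tight edges, one in the matching and one leading to its parent in a shortest-path tree. In $M_\theta$, the factor $\bar\mu(v)$ counts the possible parents, $e^{\theta(u-v)}$ is the tilt of the matching edge, and $e^{-G_\mu(v)}$ is the probability that no edge violates dual feasibility. For $\theta=0$ the optimal $\mu$ is logistic, as in [1].

### 1.4 Related literature

For the spanning tree, Janson [9] proved a central limit theorem, and its variance was evaluated in [10]. Exponential concentration goes back to McDiarmid [13]. Flaxman [7] showed that the lower tail, too, is no smaller than exponential in $N$. These results, stated mostly for uniform costs, give the speed but not the rate.

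For the assignment problem, the exact mean was found in [11, 16], concentration in [18], and the variance in [19]. Malatesta, Parisi and Sicuro [12] studied large deviations of the related random-link matching problem by the non-rigorous replica method. Recently, Wästlund [20] studied the exact moment generating function at finite $N$, and Mordant [14] proved a central limit theorem. The change of variables to shortest-path dual potentials in Sect. 4.1, with its exponential gaps and its tree determinant, is to our knowledge due to [14]. We prove the version that we need and claim no novelty for it.

The LDP in [2] concerns the components of a random graph at a single time, whereas the cost of the spanning tree depends on all times. The LDPs for empirical neighbourhood distributions in [3, 4] apply to continuous functionals of the local structure, and their rate functions are entropies of laws on rooted trees. They do not directly control unbounded costs and do not provide (1.2) or (1.3). We know of no earlier rigorous identification of the rate function for either problem.

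## 2 The shape of the rate functions

The variational formulas can be evaluated at both ends of the range.

**Proposition 2.1** (Extreme deviations).

*(i) For the spanning tree,*
$$I_{\rm Tr}(c)=\log\tfrac1c-1+o(1)\quad(c\downarrow0),\qquad I_{\rm Tr}(c)=\tfrac c2-\tfrac12-\log2+o(1)\quad(c\to\infty).$$

*(ii) For the assignment problem, $\log\frac1c\le I_{\rm As}(c)\le\log\frac1c+c$ for $0<c\le1$, and*
$$I_{\rm As}(c)=c-2\log c+O(1)\quad(c\to\infty).$$

The proof is in Sect. 6. For small $c$, both rates agree asymptotically with the union bound over all feasible solutions. For large $c$ the models differ. Making all edges of $K_N$ expensive has rate $c/2$, which is optimal for the tree up to a constant. Making one row expensive in the assignment problem has rate $c$, which misses the optimum by $2\log c+O(1)$.

## 3 Exponential moments for the spanning tree

In this section we prove the following.

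**Proposition 3.1.** *For every $\theta<\frac12$, $\Lambda_N(\theta)\to\Lambda_{\rm Tr}(\theta)\in\mathbb R$.*

### 3.1 A cut-off in time

Let $k(s)$ be the number of components of the graph formed by the edges with $x_e\le s$. By Kruskal's algorithm, $S=\int_0^\infty(k(s)-1)\,ds$. For $b>0$, put $S_b=\int_0^b(k(s)-1)\,ds$. This is the sum of $x_e\wedge b$ over the minimum spanning tree, and also the optimal cost for the capped costs $x_e\wedge b$.

**Lemma 3.2** (Cut-off). *Let $0\le\theta<\frac12$ and $\theta_b=\theta-\frac1b\log(1-2\theta)$. Then*
$$\mathbb Ee^{\theta S}\le(1-2\theta)^{-N}\qquad\text{and}\qquad\mathbb Ee^{\theta S}\le\mathbb Ee^{\theta_bS_b}.$$

*Proof.* If there are $k$ components, then at least $(k-1)(2N-k)/2\ge(k-1)N/2$ pairs of vertices lie in different components. The next merger therefore occurs at rate at least $(k-1)/2$. The growth of the integral until that merger is exponential with mean at most $2$. By the Markov property,
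$$\mathbb E\big[e^{\theta(S-S_b)}\,\big|\,\text{history up to time }b\big]\le(1-2\theta)^{-(k(b)-1)}.$$
Take $b=0$ for the first claim, and use $k(b)-1\le S_b/b$ for the second. ∎

The same argument gives $\mathbb ES\le2N$. Hence $\overline\Lambda=\limsup_N\Lambda_N$ is finite and convex on $(-\infty,\frac12)$, and in particular continuous there.

### 3.2 Forests with types

Fix $\theta$ and $\delta>0$, and write $w=w_\theta$. A *type map* is a map $\ell\colon[N]\to\mathbb N$. Let $n_l$ be the number of vertices of type $l$, and put $g_0=0$ and
$$g_l=\frac{n_1+\dots+n_l}N,\qquad\Delta_l=g_l\,w(l\delta)-g_{l-1}\,w((l-1)\delta).$$
A rooted forest with edge costs is *compatible* with $\ell$ if every non-root vertex $i$, with parent $j$, satisfies
$$\ell_i=\max\{\ell_j,\lceil x_{ij}/\delta\rceil\}.\tag{3.1}$$
Give each edge the weight $e^{\theta x}\,dx/N$. For a vertex of type $l$, the total weight of all pairs (parent, cost) satisfying (3.1) is exactly $\Delta_l$, if the vertex may be its own parent.

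Let $t^\ell$ be the step function equal to $l\delta$ on $(g_{l-1},g_l]$, and put $P=\int_0^1g\,t^\ell(g)\,dg$. Sorting the vertices by type gives
$$\frac\delta N\sum_{i<j}\max(\ell_i,\ell_j)=NP-\frac\delta{2N}\sum_i\ell_i,\qquad \delta\sum_i\ell_i\le2NP.\tag{3.2}$$
The inequality holds because $t^\ell$ is non-decreasing.

**Lemma 3.3** (Lower bound). *$\liminf_N\Lambda_N(\theta)\ge F_\theta(t)$ for every $t\in\mathcal T$.*

*Proof.* Choose counts $n_l$ such that $n_l/N$ tends to the length of $\{g:\lceil t(g)/\delta\rceil=l\}$, with $n_l=0$ if this length is zero. Only finitely many types occur. Take a type map with these counts and a compatible spanning tree, rooted at the first vertex of the lowest occupied type. Require that $x_{ij}>\delta\max(\ell_i,\ell_j)$ for every pair outside the tree.

By (3.1), all edges on the tree path from $i$ to $j$ have cost at most $\delta\max(\ell_i,\ell_j)$. So the tree is the minimum spanning tree. The costs and the root determine the tree and the type map, so each cost configuration is obtained at most $N$ times. By (3.2), the probability of the requirement, multiplied by the factors $e^{-x_e/N}$ from the densities of the tree edges, is at least $e^{-NP}$.

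It remains to sum the weights of compatible trees. A cycle of parents can only occur within one type. A vertex of type $l$ chooses each vertex of its own type with weight $\alpha=w(l\delta)/N$. It chooses a lower type with total weight $\beta=g_{l-1}[w(l\delta)-w((l-1)\delta)]$. By Cayley's formula for forests, the acyclic choices for type $l$ have total weight
$$\beta(\beta+n_l\alpha)^{n_l-1}=\beta\,\Delta_l^{\,n_l-1}.$$
Here $\beta$ is bounded away from zero, except for the lowest occupied type. For that type the total weight is $n_l^{n_l-2}\alpha^{n_l-1}=\Delta_l^{n_l-1}/n_l$.

Summing over the $N!/\prod_ln_l!$ type maps, we obtain
$$\liminf_N\Lambda_N(\theta)\ge\sum_l(g_l-g_{l-1})\log\frac{\Delta_l}{g_l-g_{l-1}}-P.$$
The sum runs over the occupied types, and all quantities now denote their limits.

Put $y(g)=g\,w(t(g))$. For an occupied type we have $t(g_l)\le l\delta$ and $t(g_{l-1})\ge(l-1)\delta$, so that $\Delta_l\ge y(g_l)-y(g_{l-1})$. By Jensen's inequality, the sum is at least $\int_0^1\log y'$. Also $P\le\int_0^1g\,t(g)\,dg+\delta/2$. Let $\delta\downarrow0$. ∎

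### 3.3 The upper bound

Put $R=\lceil\sqrt N\rceil$, and call a component *large* if it has at least $R$ vertices and *small* otherwise. Let $T_i$ be the time at which the component of $i$ becomes large. The *pond* of $i$ is its component just before time $T_i$.

Delete from the minimum spanning tree every edge that joined two large components. Call the resulting forest $\mathcal F$ and its cost $S'$.

Each tree of $\mathcal F$ starts from a *seed*, which is a large component formed by the merger of two small ones. It then grows by attaching ponds. So $\mathcal F$ has at most $\sqrt N$ trees, and
$$S'\le S,\qquad S_b\le S'+b\sqrt N.\tag{3.3}$$
Root each tree at the first vertex of its seed. A non-root vertex $i$ with parent $j$ then satisfies $T_i=\max(T_j,x_{ij})$. Hence $\mathcal F$ is compatible with the type map $\ell_i=\lceil T_i/\delta\rceil$. Note also that $\mathcal F$ and its costs determine all times $T_i$ and all ponds.

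**Lemma 3.4** (Upper bound). *For $\theta\in\mathbb R$ and $0<\lambda<1$,*
$$\limsup_N\frac1N\log\mathbb Ee^{\theta S'}\le\Lambda_{\rm Tr}(\theta/\lambda)-\log\lambda.$$

*Proof. Step 1: absent edges.* If $x_{ij}<\max(T_i,T_j)$, then $i$ and $j$ lie in a common small component at time $x_{ij}$, and so they have the same pond. Hence every pair in different ponds has $x_{ij}\ge\max(T_i,T_j)$. Such a pair contributes a factor at most $\exp(-\max(T_i,T_j)/N)$. This factor comes from the density if the pair is in $\mathcal F$, and is a probability otherwise.

Ponds have fewer than $R$ vertices, and $\delta\ell_i-\delta<T_i\le\delta\ell_i$. By (3.2), the product of these factors is therefore at most
$$\exp\big(-NP+(R+1)P+\tfrac12\delta N\big)\le\exp\Big(-\lambda NP-\frac{(1-\lambda)\delta}4\sum_i\ell_i+\tfrac12\delta N\Big),\tag{3.4}$$
as soon as $R+1\le(1-\lambda)N/2$.

*Step 2: trees and labellings.* Fix the counts $(n_l)$. There are at most $\prod_l(N/n_l)^{n_l}$ type maps and at most $(N+1)^{\sqrt N}$ sets of roots. If we drop the condition of acyclicity, each non-root vertex of type $l$ contributes the weight $\Delta_l$. A root contributes $1$, which is at most $\Delta_lN/w(\delta)$. The total weight is thus at most
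$$e^{o(N)}\exp\Big(N\sum_l(g_l-g_{l-1})\log\frac{\Delta_l}{g_l-g_{l-1}}\Big),\tag{3.5}$$
uniformly in the counts.

*Step 3: comparison with (1.2).* Let $y$ be the linear interpolation of $(0,0)$ and the points $(g_l,g_lw(l\delta))$ for the occupied types $l$. The ratio $y(g)/g$ is constant on the first segment and increasing afterwards. So $y(g)=g\,w(t(g))$ for some $t\in\mathcal T$, and $t\le t^\ell$. Moreover, $\Delta_l\le y(g_l)-y(g_{l-1})$ for occupied $l$. Using $w_\theta(t)=w_{\theta/\lambda}(\lambda t)/\lambda$, we get
$$\sum_l(g_l-g_{l-1})\log\frac{\Delta_l}{g_l-g_{l-1}}-\lambda P\le\int_0^1\big[\log y'-\lambda g\,t\big]\,dg=F_{\theta/\lambda}(\lambda t)-\log\lambda.$$

*Step 4: sum over the counts.* The counts encode a partition of the integer $\sum_i\ell_i$. For $a>0$, the sum of $e^{-a\sum_i\ell_i}$ over all counts is therefore at most $\prod_{m\ge1}(1-e^{-am})^{-1}<\infty$. Combine this with (3.4), (3.5) and Step 3, and let $\delta\downarrow0$. ∎

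*Proof of Proposition 3.1.* By Lemma 3.3, it suffices to show $\overline\Lambda(\theta)\le\Lambda_{\rm Tr}(\theta)$.

If $\theta\le0$, then (3.3) and Lemma 3.4 give $\overline\Lambda(\lambda\theta)\le\Lambda_{\rm Tr}(\theta)-\log\lambda$. Let $\lambda\uparrow1$.

If $0<\theta<\frac12$, take $0<\theta'<\theta$ and $b$ so large that $\theta'_b<\theta$. Lemma 3.2, (3.3) and Lemma 3.4 with $\lambda=\theta'_b/\theta$ give
$$\overline\Lambda(\theta')\le\Lambda_{\rm Tr}(\theta)-\log(\theta'_b/\theta).$$
Let $b\to\infty$ and then $\theta'\uparrow\theta$. ∎

## 4 Exponential moments for the assignment problem

The goal of this section is the following counterpart of Proposition 3.1.

**Proposition 4.1.** *For every $\theta<1$, $\Lambda_N(\theta)\to\Lambda_{\rm As}(\theta)\in\mathbb R$.*

### 4.1 The distribution of the optimal cost

For $u\in\mathbb R^N$, write $L=L_u=\frac1N\sum_i\delta_{u_i}$ and $G=G_L$. We compare $S$ with an auxiliary variable. Let $\xi_1,\dots,\xi_{N-1},\eta_1,\dots,\eta_N$ be independent standard exponential variables. Define $u_1=0<u_2<\dots<u_N$ and $v_i\le u_i$ by
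$$u_{j+1}-u_j=\frac{N\xi_j}{j(N-j)},\qquad\int_{v_i}^{u_i}\bar L(v)\,dv=\eta_i.$$
Put $Y_i=u_i-v_i$ and $S^*=\sum_iY_i$.

Below, integration over $\mathbb R^m/\mathbb R$ means integration modulo common translations, with one coordinate fixed at zero.

**Lemma 4.2** (The distribution of $S$). *For every measurable $\varphi\ge0$,*
$$N^{-1}\,\mathbb E\varphi(S^*)\le\mathbb E\varphi(S)\le N^2\,\mathbb E\varphi(S^*).\tag{4.1}$$
*Moreover, for $\theta<1$,*
$$\mathbb Ee^{\theta S^*}=\frac{N!}{N^{N+1}}\int_{\mathbb R^N/\mathbb R}\prod_iM_\theta(L_u,u_i)\,du.\tag{4.2}$$

*Proof. Step 1: the certificate.* Fix a root column $\rho$. A *certificate* consists of

- a bijection $\pi$ from the columns to the rows;
- a map $f$ from the columns other than $\rho$ to the rows, such that iterating $\pi^{-1}\circ f$ always leads to $\rho$;
- numbers $(u_i)$ and $(v_j)$, modulo a common translation, with $x_{ij}\ge u_i-v_j$ for all $i,j$, and with equality if $i=\pi(j)$ or $i=f(j)$.

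Almost surely there is exactly one certificate. To see this, give the arc $j'\to j$ between columns the length $x_{\pi(j')j}-x_{\pi(j')j'}$. There is no negative cycle exactly when $\pi$ is optimal. The remaining conditions say that $v_\rho-v_j$ is the distance from $\rho$ to $j$, and that $\pi^{-1}\circ f$ is the parent map of a shortest-path tree. The optimal matching and the shortest paths are almost surely unique. We have $S=\sum_iu_i-\sum_jv_j$.

The $2N-1$ tight edges form a spanning tree of $K_{N,N}$, so the change from their costs to $(u,v)$ has Jacobian one. Each pair $(i,j)$ contributes $e^{-(u_i-v_j)_+/N}$, either from its density or as the probability of the inequality. Tight edges also contribute $1/N$ and must have non-negative cost. Averaging over $\rho$ yields
$$\mathbb E\varphi(S)=N^{-2N}\sum_\pi\int_{\mathbb R^{2N}/\mathbb R}\varphi\Big(\sum_iu_i-\sum_jv_j\Big)\,A\,\prod_j\mathbf 1_{\{v_j\le u_{\pi(j)}\}}e^{-G(v_j)}\,du\,dv.\tag{4.3}$$
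Here $A$ is the number of pairs $(\rho,f)$ as above with $u_{f(j)}\ge v_j$ for all $j\ne\rho$.

*Step 2: counting the trees.* Put $d_j=N\bar L(v_j)$, the number of rows $i$ with $u_i\ge v_j$. We claim that
$$N^{-2}\prod_jd_j\le A\le N\prod_jd_j.\tag{4.4}$$
The upper bound follows by dropping acyclicity. For the lower bound, number the columns so that $u_{\pi(1)}>\dots>u_{\pi(N)}$, and take $\rho=1$. The possible parents of column $j$ are the columns $1,\dots,d_j$, and $d_j\ge j$.

Let $Q$ be the Markov kernel that moves from $j$ to a uniform element of $\{1,\dots,d_j\}$. Let $D_m$ be the determinant of ${\rm Id}-Q$ restricted to $\{m,\dots,N\}$, with $D_{N+1}=1$. By the matrix-tree theorem, the number of admissible maps $f$ is $D_2\prod_{j\ge2}d_j$.

By Cramer's rule, $D_m/D_{m+1}$ is the probability that the chain started at $m$ reaches $\{1,\dots,m-1\}$ before returning to $m$. From every state $j\ge m$, the states $1,\dots,m$ are equally likely at the next step. So this probability is $1-1/m$. Hence $D_2=1/N$, and (4.4) follows.

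*Step 3: integration.* Replace $A$ by $\prod_jd_j$ in (4.3). All $N!$ bijections then give the same contribution, and the right-hand side becomes
$$\frac{N!}{N^N}\int_{\mathbb R^N/\mathbb R}du\int\varphi\Big(\sum_i(u_i-v_i)\Big)\prod_i\mathbf 1_{\{v_i\le u_i\}}\bar L(v_i)e^{-G(v_i)}\,dv_i.\tag{4.5}$$
Order the $u_i$, which produces a factor $N!$, and substitute $\xi$ and $\eta$. We have $G'=-\bar L$, $G(v_i)=G(u_i)+\eta_i$ and
$$\sum_iG(u_i)=\sum_j\frac{j(N-j)}N(u_{j+1}-u_j)=\sum_j\xi_j.$$
Thus (4.5) equals
$$\frac{(N!)^2}{N^N}\prod_{j=1}^{N-1}\frac N{j(N-j)}\;\mathbb E\varphi(S^*)=N\,\mathbb E\varphi(S^*).$$
Together with (4.4), this gives (4.1). Taking $\varphi(s)=e^{\theta s}$ gives (4.2). ∎

We record two bounds. We have $Y_i=\eta_i+\int_{v_i}^{u_i}(1-\bar L)$, and $\bar L\ge(N-i+1)/N$ on $(-\infty,u_i]$. Therefore
$$Y_i\le\eta_i+\sum_{j<i}\frac{\xi_j}{N-j},\qquad Y_i\le\frac{N\eta_i}{N-i+1}.\tag{4.6}$$
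The first bound gives $S^*\le\sum_i\eta_i+\sum_j\xi_j$. With (4.1), the two bounds yield
$$\limsup_N\Lambda_N(\theta)\le-2\log(1-\theta)\qquad(0\le\theta<1),\tag{4.7}$$
$$\Lambda_N(\theta)\ge-1-\log(1+|\theta|)-\frac{\log N}N\qquad(\theta\le0).\tag{4.8}$$

### 4.2 Exponential rates

**Lemma 4.3** (Stability). *Suppose that $\mu$ and $\mu'$ can be coupled within distance $\delta$, and that $|u-u'|\le\delta$. Then*
$$M_\theta(\mu,u)\le e^{2\delta(1+|\theta|)}M_\theta(\mu',u').$$

*Proof.* Translating $\mu'$ and $u'$ together does not change $M_\theta(\mu',u')$. After a translation by $\delta$, the coupling moves every point to the right by at most $2\delta$, and $u\le u'\le u+2\delta$. Hence $\bar\mu\le\bar\mu'$ and $G_{\mu'}\le G_\mu+2\delta$. Compare the integrands and the domains of integration. ∎

*Proof of Proposition 4.1.* By Lemma 4.2, it suffices to analyse (4.2). The prefactor is $e^{-N+o(N)}$.

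*Step 1: lower bound.* Let $\mu\in\mathcal P$ be supported in an interval of length $B$, and let $U_1,\dots,U_N$ be independent with law $\mu$. The integral in (4.2) is at least $1/B$ times the integral over the $N$-th power of that interval. By Jensen's inequality it is therefore at least
$$B^{-1}\exp\big(Nh(\mu)+N\,\mathbb E\log M_\theta(L_U,U_1)\big).$$
By the Glivenko–Cantelli theorem and dominated convergence, $M_\theta(L_U,U_1)\to M_\theta(\mu,U_1)$ almost surely.

Restricting the integral that defines $M_\theta$ to $[U_1-1,U_1]$ gives $M_\theta(L_U,U_1)\ge a\,\bar L_U(U_1)$, with a constant $a=a(B,\theta)>0$. The variable $\bar L_U(U_1)$ is uniform on $\{1/N,\dots,1\}$. So the negative parts of the logarithms are uniformly integrable, and Fatou's lemma gives $\liminf_N\Lambda_N(\theta)\ge\Lambda_{\rm As}(\theta)$.

*Step 2: spread-out types are negligible.* The event $\sum_j\xi_j>KN$ contributes at most
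$$(1-\theta_+)^{-N}\,\mathbb E\Big[e^{\theta_+\sum_j\xi_j};\ \sum_j\xi_j>KN\Big]$$
to $\mathbb Ee^{\theta S^*}$. Since $\theta_+<1$, the exponential rate of this bound tends to $-\infty$ as $K\to\infty$. So we may restrict (4.2) to $\sum_j\xi_j\le KN$, with $K$ large and fixed. Since $j(N-j)/N\ge\frac12\min(j,N-j)$, this implies
$$\sum_i|u_i-u_{\rm med}|\le2KN,\tag{4.9}$$
where $u_{\rm med}$ is the $\lceil N/2\rceil$-th smallest coordinate.

*Step 3: upper bound.* Write the integral in (4.2) as $1/\delta$ times an integral over $\{\min_iu_i\in[0,\delta)\}$. Let $n_l$ be the number of $u_i$ in $[l\delta,(l+1)\delta)$. Under (4.9), the counts $(n_l)$ are determined by two integer partitions of size $O(N)$, one for each side of the median. There are thus only $e^{O(\sqrt N)}$ possible counts.

For given counts, let $\mu\in\mathcal P$ have density $n_l/(N\delta)$ on $[l\delta,(l+1)\delta)$. The corresponding set of vectors $u$ has volume
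$$\delta^N\frac{N!}{\prod_ln_l!}\le e^{Nh(\mu)}.$$
On this set, Lemma 4.3 gives
$$\frac1N\sum_i\log M_\theta(L_u,u_i)\le\int\log M_\theta(\mu,\cdot)\,d\mu+2\delta(1+|\theta|).$$
Sum over the counts and let $\delta\downarrow0$. This shows $\limsup_N\Lambda_N(\theta)\le\Lambda_{\rm As}(\theta)$. The limit is finite by (4.7) and (4.8). ∎

## 5 Proofs of Theorems 1.1 and 1.2

Write $\theta_*=\frac12$ for the tree and $\theta_*=1$ for the assignment. The functions $\Lambda_N$ are convex, so their convergence to $\Lambda$ is locally uniform on $(-\infty,\theta_*)$.

We have not shown that $\Lambda$ is differentiable everywhere, so the Gärtner–Ellis theorem does not apply directly. We treat the two tails separately. For $c>0$, put
$$I_+(c)=\sup_{0\le\theta<\theta_*}[\theta c-\Lambda(\theta)],\qquad I_-(c)=\sup_{\theta\le0}[\theta c-\Lambda(\theta)].$$

### 5.1 The typical value

**Lemma 5.1.** *$\Lambda$ is differentiable at $0$, with $\Lambda_{\rm Tr}'(0)=\zeta(3)$ and $\Lambda_{\rm As}'(0)=\zeta(2)$.*

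*Proof.* It suffices to prove differentiability. Convexity then gives $\mathbb EW_N=\Lambda_N'(0)\to\Lambda'(0)$, and (1.1) identifies the value.

*The tree.* Reveal the costs one at a time. The martingale increments of $S_b$ are bounded by $b$. Their conditional variances are at most $b^3/N$, since $\mathbb P(x_e<b)\le b/N$. Hence
$$\log\mathbb Ee^{\theta(S_b-\mathbb ES_b)}\le\theta^2b^3N\qquad(|\theta|b\le1).$$
Let $m\le2$ be a limit point of $\mathbb ES_b/N$. Use $S\ge S_b$ for $\theta<0$ and Lemma 3.2 for $\theta>0$. This gives
$$m\le\Lambda'(0-)\le\Lambda'(0+)\le(1+2/b)\,m.$$
Let $b\to\infty$.

*The assignment.* Fix $\kappa\in(0,1)$, and write $S^*=S_1+S_2$ with $S_1=\sum_{i\le(1-\kappa)N}Y_i$. We have $\partial Y_i/\partial\eta_i=1/\bar L(v_i)$, which is at most $1/\kappa$ for the terms of $S_1$.

The derivative of $Y_i$ with respect to the gap $u_{j+1}-u_j$ is $1-(1-j/N)/\bar L(v_i)$ if $v_i<u_j<u_i$, and is zero otherwise. It lies in $[0,j/N]$. Thus $0\le\partial Y_i/\partial\xi_j\le\mathbf 1_{\{j<i\}}/(N-j)$. So $S_1$ is $1/\kappa$-Lipschitz in each of its $2N-1$ exponential variables.

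Revealing these variables one at a time and symmetrizing each increment gives
$$\mathbb Ee^{\theta(S_1-\mathbb ES_1)}\le(1-\theta^2/\kappa^2)^{-2N}\qquad(|\theta|<\kappa).$$
By (4.6),
$$S_2\le\sum_{i>(1-\kappa)N}\eta_i+\sum_j\xi_j\min\Big\{1,\frac{\kappa N+1}{N-j}\Big\}.$$
Since $-\log(1-s/2)\le s$ on $[0,1]$, we get $\mathbb Ee^{S_2/2}\le e^{\varepsilon(\kappa)N+o(N)}$, where $\varepsilon(\kappa)=\kappa(2+\log\frac1\kappa)$.

Let $m$ be a limit point of $\mathbb ES_1/N$. Use $S^*\ge S_1$ for $\theta<0$, and Hölder's inequality with exponents $1/(1-2\theta)$ and $1/(2\theta)$ for small $\theta>0$. This gives
$$m\le\Lambda'(0-)\le\Lambda'(0+)\le m+2\varepsilon(\kappa).$$
Let $\kappa\downarrow0$. ∎

### 5.2 The upper tail

**Lemma 5.2.** *In both models, $\frac1N\log\mathbb P(W_N\ge c)\to-I_+(c)$ for every $c>0$.*

*Proof.* Put $\psi_N(c)=-\frac1N\log\mathbb P(S\ge Nc)$. Chernoff's bound gives $\liminf_N\psi_N(c)\ge I_+(c)$.

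The optimal cost is a minimum of linear functions of the costs, so the set $\{(x,c):S(x)\ge Nc\}$ is convex. The costs have a log-concave joint density. Marginals of log-concave functions are log-concave by Prékopa's theorem [17], so $\psi_N$ is convex.

Moreover, $\psi_N(0)=0$ and $\psi_N(c)\le\theta_*c$. For the tree, this follows by requiring all costs to exceed $Nc/(N-1)$. For the assignment, require all costs in the first row to exceed $Nc$. Hence $\psi_N$ has at $c$ a supporting line of slope $s\in[0,\theta_*]$, and $sc-\psi_N(c)\ge0$.

Fix a small $\varepsilon>0$. If $s\le\varepsilon$, then $\psi_N(c)\le\varepsilon c$. Otherwise put $\theta=s-\varepsilon$. The supporting line gives
$$\mathbb Ee^{\theta S}=1+\theta N\int_0^\infty e^{N(\theta z-\psi_N(z))}\,dz\le\Big(1+\frac1\varepsilon\Big)e^{N(sc-\psi_N(c))}.$$
Thus $\psi_N(c)\le\theta c-\Lambda_N(\theta)+\varepsilon c+o(1)$. Since $\Lambda_N\to\Lambda$ uniformly on $[0,\theta_*-\varepsilon]$, both cases give $\limsup_N\psi_N(c)\le I_+(c)+\varepsilon c$. ∎

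### 5.3 The lower tail

We start with the tree, where the variational formula provides the necessary smoothness. For $\theta<0$ and $t\in\mathcal T$, the function $y(g)=g\,w_\theta(t(g))$ satisfies $y(1)<1/|\theta|$. Jensen's inequality gives $\Lambda_{\rm Tr}(\theta)\le-\log|\theta|$. The constant function $t=|\theta|^{-1/2}$ then shows that
$$\Lambda_{\rm Tr}(\theta)=-\log|\theta|+o(1)\qquad(\theta\to-\infty).\tag{5.1}$$

**Lemma 5.3.** *$\Lambda_{\rm Tr}$ is differentiable on $(-\infty,0]$, and $\frac1N\log\mathbb P(W_N^{\rm Tr}\le c)\to-I_-(c)$ for every $c>0$.*

*Proof.* Fix $\theta<0$. For $\lambda>0$, substitute $z=w_{\theta/\lambda}(t)$ in (1.2). This gives
$$\Lambda_{\rm Tr}(\theta/\lambda)=\sup_z\int_0^1\Big[\log(gz)'-g\,\frac\lambda\theta\log\Big(1+\frac{\theta z}\lambda\Big)\Big]dg,$$
where $z$ ranges over the positive non-decreasing Lipschitz functions with $\lambda+\theta z(1)>0$.

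The set of admissible pairs $(\lambda,z)$ is convex. The function $z\mapsto\theta^{-1}\log(1+\theta z)$ is convex, so its perspective $(\lambda,z)\mapsto\frac\lambda\theta\log(1+\theta z/\lambda)$ is jointly convex. Hence $\lambda\mapsto\Lambda_{\rm Tr}(\theta/\lambda)$ is concave.

On the other hand, $\Lambda_{\rm Tr}$ is convex, and $\lambda\mapsto\theta/\lambda$ is a smooth increasing change of variable. The one-sided derivatives of $\Lambda_{\rm Tr}$ at $\theta$ must therefore agree. Lemma 5.1 covers $\theta=0$.

By (5.1), the derivative takes every value in $(0,\zeta(3))$. For such $c$, the claim follows from the Gärtner–Ellis theorem [21, Theorem 2.3.6] and the continuity of $I_-$. For $c\ge\zeta(3)$ it follows by monotonicity, since $I_-(c)\to0$ as $c\uparrow\zeta(3)$. ∎

For the assignment problem we use two published results. A real function $\nu$ on the $N$-element subsets of a finite set is *M-convex* if, for all $B,B'$ and $j\in B\setminus B'$, there is $j'\in B'\setminus B$ with
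$$\nu(B)+\nu(B')\ge\nu(B-j+j')+\nu(B'+j-j').$$

**(a)** If $\nu$ is M-convex and $\theta\le0$, then the law proportional to $e^{\theta\nu(B)}$ is strongly log-concave (Brändén and Huh [5, Theorems 2.30 and 3.14]).

**(b)** Consider a strongly log-concave law on $N$-element sets, and a function $\phi$ that changes by at most $b$ when one element is exchanged. Then $\mathbb P(|\phi-\mathbb E\phi|\ge a)\le2e^{-a^2/(2Nb^2)}$ (Cryan, Guo and Mousa [6, Corollary 2]). In particular, ${\rm Var}\,\phi\le4Nb^2$.

Let $S_b$ now denote the optimal assignment cost for the capped costs $x_{ij}\wedge b$.

**Lemma 5.4** (Concentration under negative tilts). *For $\theta\le0$, the variance of $S_b$ under the law tilted by $e^{\theta S_b}$ is at most $4Nb^2$.*

*Proof.* Sample $m\ge N$ independent columns of capped costs. For a set $B$ of $N$ columns, let $\nu(B)$ be the optimal cost of assigning them to the rows.

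The function $\nu$ is M-convex; see also [15]. Indeed, superimpose optimal matchings for $B$ and $B'$. The alternating path that starts at $j\in B\setminus B'$ ends at some $j'\in B'\setminus B$, and switching along it preserves the total cost. Exchanging one column changes $\nu$ by at most $b$.

By (a) and (b), $\nu$ has variance at most $4Nb^2$ under the law proportional to $e^{\theta\nu}$. Now let $m\to\infty$. By the law of large numbers for bounded U-statistics, this variance converges to the tilted variance of $S_b$. ∎

**Lemma 5.5.** *$\frac1N\log\mathbb P(W_N^{\rm As}\le c)\to-I_-(c)$ for every $c>0$.*

*Proof.* The upper bound is Chernoff's. For the lower bound, fix $\varepsilon\in(0,1)$ and $b>0$.

*Step 1: capped costs.* Put $K_N(\theta)=\frac1N\log\mathbb Ee^{\theta S_b}$. Since $S_b\le S$, we have $K_N\ge\Lambda_N$ on $(-\infty,0]$. By (4.8), the function $\theta c-K_N(\theta)$ attains its maximum over $\theta\le0$ at some $\theta_N\in[-C,0]$, where $C$ depends only on $c$.

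Either $K_N'(\theta_N)=c$, or $\theta_N=0$ and $K_N'(0)\le c$. By Lemma 5.4, for large $N$ the event $|S_b-NK_N'(\theta_N)|\le\varepsilon N$ has probability at least $\frac12$ under the tilt $\theta_N$. Undoing the tilt gives
$$\mathbb P\big(S_b\le N(c+\varepsilon)\big)\ge\tfrac12\exp\big(-N[\theta_Nc-K_N(\theta_N)+C\varepsilon]\big)\ge e^{-N[I_-(c)+C\varepsilon+o(1)]}.$$
The last step uses $K_N\ge\Lambda_N$ and the uniform convergence of $\Lambda_N$ on $[-C,0]$.

*Step 2: removing the cap.* Realize the costs as $x=\min\{x'/(1-\varepsilon),\,x''/\varepsilon\}$, where $x'$ and $x''$ are independent copies of $x$. Suppose that $S_b(x')\le N(c+\varepsilon)$. Discarding the capped edges leaves a partial matching of $x'$-cost at most $N(c+\varepsilon)$, which misses $m\le N(c+\varepsilon)/b$ rows.

Match these rows greedily to the unused columns, using only edges with $x''\le\varepsilon$. This succeeds with probability
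$$\prod_{i=1}^m\big(1-e^{-\varepsilon i/N}\big)\ge\Big(\frac{\varepsilon m}{2eN}\Big)^m,$$
which is at least $e^{-\varepsilon N}$ if $b$ is large enough. On success, $S\le N(c+\varepsilon)/(1-\varepsilon)+m$.

Let $b\to\infty$ and then $\varepsilon\downarrow0$. For every $c'>c$ we obtain
$$\liminf_N\frac1N\log\mathbb P(W_N\le c')\ge-I_-(c).$$
The function $I_-$ is finite and convex on $(0,\infty)$ by (4.8), hence continuous. Letting $c\uparrow c'$ finishes the proof. ∎

### 5.4 Conclusion

Let $\zeta=\Lambda'(0)$. By convexity, $I=I_-$ on $(0,\zeta]$ and $I=I_+$ on $[\zeta,\infty)$. Both are finite there, by (5.1), (4.8) and $\theta_*<\infty$. By Lemma 5.1, $\zeta$ is the only zero of $I$. Being convex, $I$ is strictly decreasing to the left of $\zeta$ and strictly increasing to the right.

In both models, $\Lambda(\theta)\le-\log|\theta|$ for $\theta<0$. For the tree this was shown before (5.1). For the assignment, summing over all matchings gives $\mathbb Ee^{\theta S}\le N!\,(1+N|\theta|)^{-N}$, so that even
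$$\Lambda_{\rm As}(\theta)\le-1-\log|\theta|\qquad(\theta<0).\tag{5.2}$$
Thus $I=\infty$ on $(-\infty,0]$, and $I$ has compact level sets.

Lemmas 5.2, 5.3 and 5.5 give the upper bound for closed sets. For an interval on one side of $\zeta$, write its probability as a difference of two tail probabilities. By strict monotonicity these have different rates, which gives the lower bound for open sets. Together with Propositions 3.1 and 4.1, this proves Theorems 1.1 and 1.2. ∎

## 6 Analysis of the rate functions

*Proof of Proposition 2.1(i).* The behaviour as $c\downarrow0$ follows from (5.1) by taking Legendre transforms. As $c\to\infty$,
$$I_{\rm Tr}(c)-\frac c2=\sup_{\theta<1/2}\Big[\big(\theta-\tfrac12\big)c-\Lambda_{\rm Tr}(\theta)\Big]\longrightarrow-\lim_{\theta\uparrow1/2}\Lambda_{\rm Tr}(\theta).$$
For fixed $t$, the value $F_\theta(t)$ is continuous and increasing in $\theta$. So the last limit equals $\sup_tF_{1/2}(t)$, and we must show that this supremum is $\frac12+\log2$.

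With $y=g\,w_{1/2}(t)$ and $v=\log y$,
$$F_{1/2}(t)=\int_0^1\Big[\log y'-2g\log\Big(1+\frac y{2g}\Big)\Big]dg\le\int_0^1\big[\log v'+(1-2g)v+2g\log(2g)\big]dg.$$
Integration by parts turns $\int(1-2g)v$ into $-\int g(1-g)v'$.  Since $\log a-pa\le-\log p-1$ for $a,p>0$, we obtain
$$F_{1/2}(t)\le\int_0^1\big[-\log(g(1-g))-1+2g\log(2g)\big]dg=\tfrac12+\log2.$$
The admissible functions $y(g)=Kg/(1+\varepsilon-g)$ approach this value as $K\to\infty$ and then $\varepsilon\downarrow0$. ∎

*Proof of Proposition 2.1(ii).* For $\theta<0$, (4.8) and (5.2) give
$$-1-\log(1+|\theta|)\le\Lambda_{\rm As}(\theta)\le-1-\log|\theta|.$$
Taking Legendre transforms yields the bounds for $0<c\le1$.

For $0\le\theta<1$, let $\mu$ be uniform on $[0,B]$ with $B=1/(1-\theta)$. For $v\le0$ we have $\bar\mu(v)=1$ and $G_\mu(v)=B/2-v$. Hence
$$M_\theta(\mu,u)\ge\frac{e^{\theta u-B/2}}{1-\theta}\qquad(0\le u\le B).$$
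Inserting this in (1.3) and using (4.7), we find
$$-2\log(1-\theta)-\tfrac32\le\Lambda_{\rm As}(\theta)\le-2\log(1-\theta).$$
Taking Legendre transforms gives $I_{\rm As}(c)=c-2\log c+O(1)$. ∎
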